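\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{ex}[equation]{Example}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\m}{\mathbf{m}}
\newcommand{\Hd}{\dim_{\mathrm{H}}}
\newcommand{\Pd}{\dim_{\mathrm{P}}}
\newcommand{\spt}{\operatorname{spt}}

\title{Furstenberg set theorem for curves with tangencies of any order}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study $(s,t)$-Furstenberg sets for families of $C^k$ graphs with tangencies of order at most $k-2$. For every $k$, we prove that the sharp bound for lines remains valid if $t\le 5s/3$, and for all $t$ if $s\ge 3/4$. For families of equal Hausdorff and packing dimension we find the sharp bound for all $s,t,k$. We then show that for $k\ge4$ this bound fails for general families, even among small finitely smooth perturbations of polynomials.
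\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper concerns Furstenberg sets built from plane curves which may be tangent to each other. We begin with the theorem for lines, due to Ren and Wang \cite{RW}, who built on work of Orponen and Shmerkin \cite{OS}.

\begin{thm}[Ren--Wang]\label{t:RW}
Let $s\in(0,1]$ and $t\in[0,2]$. If $F\subset\R^2$ meets each line of a $t$-dimensional family in a set of Hausdorff dimension at least $s$, then
\begin{equation}\label{RWbound}
\Hd F\ge\min\{s+t,\tfrac{3s+t}{2},s+1\}.
\end{equation}
\end{thm}

Orponen, Py\"or\"al\"a and Yi \cite{OPY} proved \eqref{RWbound} for graphs which always cross transversally, and asked what happens once tangencies are allowed. Their setting is the case $k=2$ of the next definition.

\begin{definition}
Let $k\ge2$. A family $\F\subset C^k([0,1])$ is \emph{$k$-transversal} with constant $\mathfrak T\ge1$ if
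\[
\sum_{j=0}^{k-1}|f^{(j)}(\theta)-g^{(j)}(\theta)|\ge\mathfrak T^{-1}\|f-g\|_{C^k},\qquad f,g\in\F,\ \theta\in[0,1].
\]
Let $s\in(0,1]$ and $t\in(0,k]$. A set $F\subset\R^2$ is an \emph{$(s,t)$-Furstenberg set of order $k$} if there is a $k$-transversal family $\F$ with $\Hd\F\ge t$ such that $\Hd(F\cap\Gamma_f)\ge s$ for all $f\in\F$. Here $\Gamma_f$ is the graph of $f$.
\end{definition}

\begin{ex}
Polynomials of degree less than $k$ form a $k$-transversal family. After localisation, so does any smooth $k$-parameter family whose $(k-1)$-jets depend non-degenerately on the parameters. For $k=3$ this covers circles and smooth cinematic families.
\end{ex}

Our first result gives a bound which does not deteriorate with $k$.

\begin{thm}\label{t:general}
Every $(s,t)$-Furstenberg set $F$ of any order $k$ satisfies
\[
\Hd F\ge\min\{s+t,\tfrac{3s+t}{2},\tfrac{7s}{3},s+1\}.
\]
In particular, the sharp bound \eqref{RWbound} holds if $t\le 5s/3$, and it holds for all $t$ if $s\ge3/4$.
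\end{thm}

\begin{remark}
For general $k$, the best earlier bound we know of is $s+\min\{s,t\}$, proved by Zahl \cite{Z} for $C^\infty$ families; see also \cite{PYZ,FLO} for $k=3$. For circles, Green, Harris, Ou, Ren and Tammen \cite{GHORT} conjectured the bound $\min\{s+t,(5s+t)/3,s+1\}$, and Xie \cite{X} proved it when $2s+t\ge3$. Theorem \ref{t:general} exceeds the conjectured bound when $s<t<\min\{5s/3,3-2s\}$. For $s\ge3/4$, it gives $\Hd F\ge s+1$ as soon as $s+t\ge2$.
\end{remark}

When $t>3s$ and $s<1/2$, lattices of polynomials of higher degree do better than lines. They lead to the exponent
\[
\Phi_k(s,t):=\min\Big\{1,\ \min_{1\le j\le k}\Big(\frac tj+\frac{(j-1)s}{2}\Big)\Big\}.
\]
The right side of \eqref{RWbound} is $s+\Phi_2(s,t)$. Our second result identifies $s+\Phi_k(s,t)$ as the answer for regular families, in the whole range of parameters. For lines, case (R1) is due to Orponen and Shmerkin \cite{OS}.

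\begin{thm}\label{t:regular}
Let $F$ be an $(s,t)$-Furstenberg set of order $k$, with family $\F$. Assume one of the following:
\begin{itemize}
\item[(R1)] $\Hd\F=\Pd\F=t$;
\item[(R2)] each $F\cap\Gamma_f$ contains a set of Hausdorff and packing dimension $s$.
\end{itemize}
Then $\Hd F\ge s+\Phi_k(s,t)$. Under \textup{(R1)} this is sharp for all $s,t,k$.
\end{thm}

For lines and for transversal families, the general case is no worse than the regular one \cite{RW,OPY}. A reduction to the regular case also drives the recent work \cite{CSWZ}. One would therefore expect Theorem \ref{t:regular} to hold without (R1) and (R2). Our third result shows that it does not.

\begin{thm}\label{t:counter}
Let $k\ge4$, let $r>k$ be an integer, and let $0<s\le1/(4r)$. Put $t=k-\binom k2s$, so that $\Phi_k(s,t)=1$. There are a map $\Pi\in C^r([0,1]^k\times[0,1])$, arbitrarily close in $C^r$ to $(p,\theta)\mapsto\sum_{j<k}p_j\theta^j$, and compact sets $K\subset[0,1]^k$ and $E\subset[0,1]$, such that
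\[
F=\{(\theta,\Pi(p,\theta)):p\in K,\ \theta\in E\}
\]
is an $(s,t)$-Furstenberg set of order $k$ with
\[
\Hd F\le s+1-\frac{(k-3)s}{8r}.
\]
\end{thm}

\begin{remark}
Two questions remain open here. We do not know whether $5s/3$ in Theorem \ref{t:general} can be raised to $3s$ for all $k$. We also do not know whether $s+\Phi_k(s,t)$ is the correct bound for unperturbed polynomials of every degree. By Theorem \ref{t:counter}, a proof would have to distinguish them from their $C^r$ perturbations, for every finite $r$.
\end{remark}

\subsection{Proof outline and structure of the paper}
In Section \ref{s:prelim} we encode a putative counterexample by a branching function $H(a,c)$. It counts curves when the point of incidence is known to accuracy $\delta^c$, and the $j$th derivative there to accuracy $\delta^{a_j}$.

In Section \ref{s:particles} we represent $H$ by a system of particles on the line. Position is logarithmic scale, and time is $c$. Informally, a particle of speed $j$ records a difference of two curves which behaves like a monomial of degree $j$. Particles can only slow down, and the mass which comes to rest before position $1$ gives a lower bound for the Furstenberg set. The theorem for lines, applied in a short window of scales, says that particles of speed $j+1$ must be accompanied by a larger density of particles of speed $j$.

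It then suffices to bound the mass flowing past one well chosen position. In the regular cases (Section \ref{s:regular}) this is a short computation. In general (Section \ref{s:general}) we bound the flow of slow particles by an argument from additive number theory, and show that fast particles cannot get through. The examples are in Section \ref{s:examples}.

Several ingredients are borrowed. Submodular branching functions of several variables were used for incidence problems by Cohen, Pohoata and Zakharov \cite{CPZ}. The particle system resembles the kinetic description of scalar conservation laws \cite{Br,LPT}. Lemma \ref{l:slow} is a relative of Mann's theorem \cite{M}, and the cutting argument in its proof is in the spirit of Besicovitch \cite{Be}. Both examples start from the lattice construction of Kaufman and Mattila \cite{KM}.

\subsection{Discretised versions of Theorems \ref{t:general} and \ref{t:regular}}
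We write $|P|_r$ for the $r$-covering number of a set $P$.

\begin{thm}\label{t:disc}
Given $k,s,t,\mathfrak T$ and $\eta>0$, there are $\epsilon,\delta_0>0$ such that the following holds for $\delta\in2^{-\N}\cap(0,\delta_0]$. Let $\F$ be a $\delta$-separated subset of the unit ball of $C^k([0,1])$ which is $k$-transversal with constant $\mathfrak T$. For $f\in\F$, let $E_f\subset[0,1)$ be $\delta$-separated. Assume that, for all balls $B_r$ of radius $r\in[\delta,1]$,
\begin{align*}
|\F|&\ge\delta^{\epsilon-t},& |\F\cap B_r|&\le\delta^{-\epsilon}(r/\delta)^t,\\
|E_f|&\ge\delta^{\epsilon-s},& |E_f\cap B_r|&\le\delta^{-\epsilon}(r/\delta)^s.
\end{align*}
Then $P=\{(\theta,f(\theta)):f\in\F,\ \theta\in E_f\}$ satisfies $|P|_\delta\ge\delta^{\eta-s-u_0}$, where
\[
u_0=\min\{t,\tfrac{s+t}2,\tfrac{4s}3,1\}.
\]
One may take $u_0=\Phi_k(s,t)$ under either of the hypotheses
\begin{itemize}
\item[(R1$'$)] $|\F|_r\le\delta^{-\epsilon}r^{-t}$ for all $r\in[\delta,1]$;
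\item[(R2$'$)] $|E_f|_r\le\delta^{-\epsilon}r^{-s}$ for all $r\in[\delta,1]$ and $f\in\F$.
\end{itemize}
\end{thm}

\subsection{From Theorem \ref{t:disc} to Theorems \ref{t:general} and \ref{t:regular}}
We follow \cite[Section 1.3]{OPY}. Fix $\eta$, and let $\epsilon$ be given by Theorem \ref{t:disc}. The $(k-1)$-jet at $0$ is a bi-Lipschitz embedding of $\F$ into $\R^k$. By countable subadditivity, we find $\alpha>0$ and a subfamily $\F_1$ of diameter at most $1$ with $\mathcal H^{t-\epsilon/2}_\infty(\F_1)>\alpha$, such that each $f\in\F_1$ has a set $A_f\subset[0,1)$ with
\[
\mathcal H_\infty^{s-\epsilon/2}(A_f)>\alpha,\qquad \{(\theta,f(\theta)):\theta\in A_f\}\subset F.
\]
Packing dimension is the countably stable version of upper box dimension. So we may also arrange $|\F_1|_r\le\alpha^{-1}r^{-t-\epsilon/2}$ under (R1), and $|A_f|_r\le\alpha^{-1}r^{-s-\epsilon/2}$ under (R2). Subtracting one member of $\F_1$ from all the others, and shearing $F$ accordingly, puts $\F_1$ in the unit ball.

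Cover $F$ by very small dyadic squares. Pigeonholing twice, we find $\delta=2^{-N}$ and a subfamily of content at least $N^{-2}$, such that for each of its members the squares of side $\delta$ cover the graph over a part of $A_f$ of content at least $N^{-2}$. The discrete Frostman lemma \cite[Lemma 3.13]{FO} now produces sets as in Theorem \ref{t:disc}. The cover therefore contains $\gtrsim\delta^{\eta-s-u_0}$ squares of side $\delta$, and $\Hd F\ge s+u_0-\eta$.

\section{Preliminaries}\label{s:prelim}

\subsection*{Notation and terminology}
Implicit constants may depend on $k$ and $\mathfrak T$. Vectors in $\R^k$ are indexed by $0,\dots,k-1$, and the symbols $\le,\vee,\wedge$ act coordinatewise. The standard basis is $e_0,\dots,e_{k-1}$, and
\[
\one=\sum_je_j,\qquad \one_{\le i}=\sum_{j\le i}e_j,\qquad \one_{>i}=\one-\one_{\le i}.
\]
A non-empty set $P$ is a \emph{$(\Delta,s,C)$-set} if $|P\cap B_r|_\Delta\le Cr^s|P|_\Delta$ for all balls $B_r$ with $r\in[\Delta,1]$. Lines $y=p_0+p_1x$ are identified with points $(p_0,p_1)$. We will use that, for $0<u<1$,
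\begin{equation}\label{Phi}
u<\Phi_k(s,t)\quad\Longleftrightarrow\quad\sum_{j=0}^{k-1}(u-js)_+<t.
\end{equation}

\subsection{Two auxiliary results}
The first is the discretised form of Theorem \ref{t:RW}. It is \cite[Theorem 4.1]{RW}, and it is also the affine case of the theorem in \cite[Section 1.2]{OPY}.

\begin{thm}\label{t:RWdisc}
Let $b\in(0,1]$, $T\in(0,2]$ and $\eta>0$. There is $\epsilon>0$ such that the following holds for small dyadic $\Delta$. Let $\mathcal L$ be a $(\Delta,T,\Delta^{-\epsilon})$-set of lines with bounded coefficients. For each $\ell\in\mathcal L$, take a $(\Delta,b,\Delta^{-\epsilon})$-set of at least $M$ dyadic $\Delta$-squares which meet $\ell$ and lie in a fixed bounded set. Then the total number of distinct squares is at least $M\Delta^{\eta-\min\{T,(T+b)/2,1\}}$.
\end{thm}

\begin{lemma}[Uniform subsets]\label{l:uniform}
Let $\Q_1,\dots,\Q_n$ be partitions of a finite set $\Omega$, and let $L=(1+\log_2|\Omega|)^n$. There is $\Omega'\subset\Omega$ with $|\Omega'|\ge|\Omega|/(2L)$ such that, for each $i$, the non-empty sets $Q\cap\Omega'$, $Q\in\Q_i$, have equal cardinality up to a factor $4nL$.
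\end{lemma}

\begin{proof}
Pigeonhole a set of at least $|\Omega|/L$ points whose $\Q_i$-cells have cardinality in $[m_i,2m_i)$ for each $i$. Repeatedly delete any $\Q_i$-cell in which fewer than $m_i/(2nL)$ of these points remain. At most $|\Omega|/m_i$ cells of $\Q_i$ are involved, so at most $|\Omega|/(2L)$ points are deleted.
\end{proof}

\subsection{The branching function}
Until the end of Section \ref{s:general}, assume that Theorem \ref{t:disc} fails. Then there are $u_1<u_0$ and a sequence of configurations with $\delta,\epsilon\to0$ and $|P|_\delta\le\delta^{-s-u_1}$. Let $\Omega=\{(f,\theta):f\in\F,\ \theta\in E_f\}$. In the definitions of partitions, powers of $\delta$ are rounded to dyadic numbers.

Call $(a,c)\in\R^k\times[0,1]$ \emph{admissible} if all the \emph{gaps} $a_j-a_{j+1}$ lie in $[0,c]$. For fixed $c$, the admissible vectors are closed under $\vee$ and $\wedge$. Let $\theta_c$ be the left endpoint of the dyadic $\delta^c$-interval containing $\theta$. Let $\Q(a,c)$ be the partition of $\Omega$ according to $\theta_c$ and the dyadic $\delta^{a_j}$-intervals containing $f^{(j)}(\theta_c)$, $0\le j<k$. For $c'\ge c$, let $\Q(a,c,c')$ be its refinement by $\theta_{c'}$.

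Suppose that $(a,c)$ is admissible and that $|(f-g)^{(j)}(\theta)|\lesssim\delta^{a_j}$ for all $j<k$. Transversality gives $\|f-g\|_{C^k}\lesssim\delta^{a_{k-1}}$. By Taylor's formula, the bounds $|(f-g)^{(j)}|\lesssim\delta^{a_j}$ then hold throughout the $\delta^c$-neighbourhood of $\theta$. Consequently each cell of $\Q(a,c,c')$ meets $O(1)$ cells of $\Q(a,c')$, and conversely.

Apply Lemma \ref{l:uniform} to a slowly growing list of these partitions, which eventually contains each one with rational parameters. This replaces $\Omega$ by a subset of proportion $\delta^{o(1)}$ on which each listed partition has cells of equal size, up to $\delta^{-o(1)}$. Along a subsequence, the limits
\[
G(a,c)=\lim\frac{\log|\Q(a,c)|}{\log(1/\delta)}
\]
exist for all rational admissible pairs. They are also the limits of the normalised Shannon entropies, for the uniform measure on $\Omega$. Put
\begin{gather*}
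H(a,c)=G(a,c)-G(0,c),\qquad\beta(c)=G(\one,c)-G(\one,0),\\
\kappa(a;c,c')=H(a,c)-H(a,c'),\qquad c\le c'.
\end{gather*}

\begin{lemma}\label{l:H}
The function $G$ extends to a Lipschitz function on all admissible pairs, and $\beta$ is non-decreasing and $1$-Lipschitz. Moreover:
\begin{itemize}
\item[(H1)] $H$ is non-decreasing and $1$-Lipschitz in each $a_j$. Also $H(a,c)=H(a\vee0,c)$, and $H(a,c)=H(\one,c)$ for $a\ge\one$.
\item[(H2)] $H(a\vee a',c)+H(a\wedge a',c)\le H(a,c)+H(a',c)$.
\item[(H3)] $\kappa(a;c,c')$ lies in $[0,c'-c]$ and is non-decreasing in $a$. In particular,
\[
G(a,c')-G(a,c)\ge\beta(c')-\beta(c).
\]
\item[(H4)] For $y,c\in[0,1]$ we have $H(y\one,0)\ge ty$, with equality under \textup{(R1$'$)}, and $\beta(c)\ge sc$, with equality under \textup{(R2$'$)}.
\item[(H5)] $H(e_0,1)+\kappa(\one;0,1)\le u_1$.
\end{itemize}
\end{lemma}

\begin{proof}
The derivatives of $f$ are bounded, and a cell of $\Q(\one,c)$ determines $f$ up to $O(1)$ choices. This gives (H1). Property (H2) is the submodularity of entropy. By the comparison of $\Q(a,c,c')$ with $\Q(a,c')$, the number $\kappa(a;c,c')$ is the normalised limit of the mutual information between $\Q(a,c)$ and $\theta_{c'}$, given $\theta_c$. This gives (H3). Together, (H1) and (H3) give the Lipschitz properties.

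We have $|\Omega|=\delta^{-s-t+o(1)}$. Cells of $\Q(y\one,0)$ have at most $\delta^{-s-t(1-y)-o(1)}$ elements, and cells of $\Q(\one,c)$ have at most $\delta^{-s(1-c)-o(1)}$. As $G(\one,0)=t$, the inequalities in (H4) follow. The reverse inequalities are immediate from (R1$'$) and (R2$'$).

Finally, $|\Q(e_0,1)|\lesssim|P|_\delta$ and $G(0,1)=\beta(1)+\kappa(\one;0,1)$. Since $\beta(1)\ge s$, we obtain (H5).
\end{proof}

We write $b=\beta'$, and we call $c$ the \emph{time}.

\section{A particle system}\label{s:particles}

We will study $H$ near the vectors
\[
w(x,c)=(x,\,x-c,\,\dots,\,x-(k-1)c),\qquad x\in\R,\ c\in(0,1).
\]

\subsection{Differentiability}
These vectors form a null set in the domain of $H$, so Rademacher's theorem does not apply. We use submodularity instead.

\begin{lemma}\label{l:diff}
There are measurable $\rho_0,\dots,\rho_{k-1}\colon\R\times(0,1)\to[0,1]$ such that for almost every $(x,c)$, with $w=w(x,c)$,
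\[
H(a,c')-H(w,c')=\sum_j\rho_j(x,c)(a_j-w_j)+o(R),\qquad R\to0,
\]
uniformly over admissible $(a,c')$ with $|a-w|_\infty\le R$ and $c\le c'\le c+R$. Moreover $\rho_j(x,c)=0$ for $x<jc$.
\end{lemma}

\begin{proof}
We restrict $c$ to a compact subinterval of $(0,1)$. Let $R$ be small and dyadic, $r=2R$, and $a^\pm=w\pm R\one$. Every $a$ with $a^-\le a\le a^+$ is admissible at time $c+r$. For $0\le i\le k-2$, define the non-negative quantities
\begin{align*}
D_i&=H(a^-+r\one_{\le i},c+r)+H(a^-+r\one_{>i},c+r)\\
&\qquad-H(a^-,c+r)-H(a^+,c+r),\\
D_*&=\kappa(a^+;c,c+r)-\kappa(a^-;c,c+r).
\end{align*}
Let $\mathcal E_R(x,c)=D_*+\sum_iD_i$.

\emph{Step 1: $\iint\mathcal E_R\,dx\,dc\lesssim R^2$.} By (H3), $\int D_*\,dx=r\kappa(\one;c,c+r)\le r^2$. To treat $D_i$, let $a(p)$ be the vector with first coordinate $0$ and gaps $p\in[0,\tau]^{k-1}$, and set
\[
\Psi_\tau(p)=\int_\R\big[H(a(p)+x\one,\tau)-H(x\one,\tau)\big]\,dx.
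\]
The integrand has bounded support. Adding $y\one$ to $a(p)$ changes the integral by $yH(\one,\tau)$, which is independent of $p$.

Let $i\le l$ and $y,y'>0$. The vector $v=y\one_{\le i}$ raises the $i$th gap by $y$, and $v'=-y'\one_{>l}$ raises the $l$th gap by $y'$. Their supports are disjoint, so (H2) gives
\[
H(a+v+v',\tau)+H(a,\tau)\ge H(a+v,\tau)+H(a+v',\tau).
\]
After integration, this says that $g_i(p,\tau):=\Psi_\tau(p+re_i)-\Psi_\tau(p)$ is non-decreasing in every coordinate of $p$. It is also non-decreasing in $\tau$, by (H3) and the inequality $a(p+re_i)\le a(p)$.

Write $\mathbf c=(c,\dots,c)$ and $\gamma(c)=g_i(\mathbf c,c+r)$. Then $|\gamma|\lesssim r$, and
\[
\int D_i\,dx=g_i(\mathbf c,c+r)-g_i(\mathbf c-re_i,c+r)\le\gamma(c)-\gamma(c-r).
\]
Integrating in $c$ completes Step 1.

\emph{Step 2: approximate additivity.} Consider the mixed differences of $H(\cdot,c+r)$ between the coordinates $\le i$ and the coordinates $>i$. They are non-negative by (H2), and they add up when a box is cut in two. So all those inside the box $[a^-,a^+]$ are at most $D_i$. By (H3), changing the time from $c'\in[c,c+r]$ to $c+r$ changes a difference $H(a,c')-H(w,c')$ by at most $D_*$. Hence, with $V_j(y)=H(w+ye_j,c+r)-H(w,c+r)$,
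\begin{equation}\label{additive}
H(a,c')-H(w,c')=\sum_jV_j(a_j-w_j)+O(\mathcal E_R)
\end{equation}
for all admissible $(a,c')$ with $a^-\le a\le a^+$ and $c\le c'\le c+r$.

\emph{Step 3: linearity.} Let
\[
\rho_j^R(x,c)=R^{-1}[H(w+Re_j,c+R)-H(w,c+R)]\in[0,1].
\]
For $R'=2^{-l}R$ and $-2^l\le i<2^l$, formula \eqref{additive} gives
\begin{equation}\label{increments}
V_j((i+1)R')-V_j(iR')=R'\rho_j^{R'}(x+iR',c)+O(\mathcal E_R).
\end{equation}
Take $l=0,1$ and use Step 1. We see that $\rho_j^R$ equals the average of $\rho_j^{R/2}(x,c)$ and $\rho_j^{R/2}(x+R/2,c)$, up to an error $O(R)$ in $L^1$. Iterate this, and let $\rho_j$ be a weak$^*$ limit point of $\rho_j^{R'}$ as $R'\to0$. The errors form a geometric series, so
\[
\Big\|\rho_j^R-\frac1R\int_0^R\rho_j(\cdot+y,\cdot)\,dy\Big\|_{L^1}\lesssim R.
\]
Now sum over dyadic $R$, and use the Lebesgue differentiation theorem in $x$. For almost every $(x,c)$ we get $\mathcal E_R=o(R)$, and $\rho_j^R(x+iR,c)\to\rho_j(x,c)$ for each $i\in\Z$.

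By \eqref{increments}, $V_j(y)=\rho_j(x,c)y+o(R)$ on the grid $2^{-l}R\Z\cap[-R,R]$, for each fixed $l$. Since $V_j$ is $1$-Lipschitz, this holds uniformly on $[-R,R]$. The expansion now follows from \eqref{additive}. The last claim of the lemma follows from (H1).
\end{proof}

\subsection{The local constraint}

\begin{proposition}\label{p:local}
For $0\le j\le k-2$ and almost every $(x,c)$ with $b(c)>0$ and $\rho_{j+1}(x,c)>0$,
\begin{equation}\label{constraint}
\rho_j(x,c)\ge\min\{1,\rho_{j+1}(x,c)+b(c)\}.
\end{equation}
\end{proposition}

\begin{proof}
Fix such a point, at which Lemma \ref{l:diff} applies and $\beta$ is differentiable. Put $b=b(c)$ and $T=\rho_j+\rho_{j+1}$. Let $\eta>0$, and take $\epsilon$ from Theorem \ref{t:RWdisc}.

Let $\lambda>0$ be small and rational. Choose a rational $c'\in[c,c+\lambda]$ and a rational $a=w(x,c)+O(\lambda)$ whose $j$th gap is $c'$ and whose other gaps are $c'-\lambda$. For $0\le y\le\lambda$, the vector $a^y=a+y(e_j+e_{j+1})$ is admissible at time $c'$. By Lemma \ref{l:diff} and (H3),
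\begin{align}
G(a^y,c')-G(a,c')&=Ty+o(\lambda),\label{frost1}\\
G(a^\lambda,c'+y)-G(a^\lambda,c')&\ge by-o(\lambda).\label{frost2}
\end{align}
Fix $\lambda$ so small that these errors are at most $\epsilon\lambda/10$. Then go far along the sequence of configurations, and write $\Delta=\delta^\lambda$.

Each cell of $\Q(a+\lambda e_j,c'+\lambda)$ meets $O(1)$ cells of $\Q(a,c')$. So we may choose $Q\in\Q(a,c')$ which meets at most
\begin{equation}\label{count}
\delta^{-[G(a+\lambda e_j,c'+\lambda)-G(a,c')]-o(1)}
\end{equation}
of them. Let $\vartheta$ be the common value of $\theta_{c'}$ on $Q$, and let $g$ be one function appearing in $Q$. For $(f,\theta)\in Q$, put $h=\delta^{-c'}(\theta-\vartheta)$ and
\[
\ell_f(h)=\delta^{-a_j}(f-g)^{(j)}(\vartheta)+\delta^{-a_{j+1}}(f-g)^{(j+1)}(\vartheta)\,h.
\]
These lines have bounded coefficients. Taylor's formula and the choice of the gaps give
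\[
\delta^{-a_j}(f-g)^{(j)}(\theta)=\ell_f(h)+O(\Delta).
\]
Hence the point $(h,\ell_f(h))$ is determined up to $O(\Delta)$ by the cell of $\Q(a+\lambda e_j,c'+\lambda)$ containing $(f,\theta)$. The $\Delta$-covering number of all these points is therefore bounded by \eqref{count}.

The cells of $\Q(a^y,c')$ in $Q$ correspond to squares of side about $\delta^y$ in the coefficient plane. Select one line from each cell $Q'\in\Q(a^\lambda,c')$ in $Q$. We use \eqref{frost1} and uniformity for $y$ in a rational grid of spacing at most $\epsilon\lambda/10$. They show that the selected lines form a $(\Delta,T,\Delta^{-\epsilon})$-set.

In the same way, use \eqref{frost2} and the uniformity of $\Q(a^\lambda,c',c'+y)$. They show that the values of $h$ in each $Q'$ form a $(\Delta,b,\Delta^{-\epsilon})$-set, with $\Delta$-covering number
\[
\delta^{-[G(a^\lambda,c'+\lambda)-G(a^\lambda,c')]+o(1)}.
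\]
Apply Theorem \ref{t:RWdisc}, compare with \eqref{count}, and let $\delta\to0$:
\begin{multline*}
[G(a+\lambda e_j,c'+\lambda)-G(a^\lambda,c'+\lambda)]+[G(a^\lambda,c')-G(a,c')]\\
\ge\lambda\big(\min\{T,\tfrac{T+b}2,1\}-\eta\big).
\end{multline*}
By Lemma \ref{l:diff}, the left side is $-\lambda\rho_{j+1}+\lambda T+o(\lambda)=\lambda\rho_j+o(\lambda)$. Thus $\rho_j\ge\min\{T,(T+b)/2,1\}$. Since $\rho_j<T$, this gives \eqref{constraint}.
\end{proof}

\subsection{Paths}
A \emph{path} is a concave piecewise affine function $\phi\colon[0,1]\to\R$ with $\phi(0)\in[0,1]$ and slopes in $\{0,\dots,k-1\}$. Paths form a compact space, parametrised by the starting point and the times at which the slope drops.

\begin{proposition}\label{p:paths}
There is a finite measure $\m$ on paths such that:
\begin{itemize}
\item[(a)] $\m\{\phi(0)\le x\}=H(x\one,0)$ for $x\in[0,1]$;
\item[(b)] $\m\{\phi(1)<1\}\le u_1$;
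\item[(c)] for almost every $c$, the measure $\m\{\phi(c)\in\cdot\,,\ \phi'(c)=j\}$ equals $\rho_j(x,c)\,dx$ if $j\ge1$, and dominates $\rho_0(x,c)\,dx$ if $j=0$.
\end{itemize}
\end{proposition}

\begin{proof}
Fix a small dyadic $R$. A \emph{digit} is a pair $(j,\ell)\in\{0,\dots,k-1\}\times R\Z$. It has speed $j$, and its position at time $c$ is $\ell+jc$. For $1\le m\le1/R$, order the digits by their positions just before time $mR$.

Identify an initial segment of this order with the vector $a$ for which $a_j$ is the largest $\ell$ such that $(j,\ell)$ is in the segment. These vectors have gaps in $[(m-1)R,mR]$, so they are admissible at time $mR$. The \emph{mass} of a digit at step $m$ is the increase of $H(\cdot,mR)$ when the digit is added to its predecessors. It lies in $[0,R]$, and only finitely many digits have positive mass.

We pass from step $m$ to step $m+1$ in two stages. First replace $H(\cdot,mR)$ by $H(\cdot,(m+1)R)$, keeping the order. By (H3), no digit gains mass. We declare the lost mass to be \emph{stopped}: it keeps its current position for ever.

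Second, let time run from just before $mR$ to just before $(m+1)R$. At finitely many moments the order changes, by reversal of disjoint blocks of at most $k$ consecutive digits. Write each reversal as a product of transpositions in which a digit passes the next one, which is slower. All intermediate initial segments have gaps in $[(m-1)R,(m+1)R]$, so they are admissible at time $(m+1)R$. By (H2), each transposition moves a non-negative mass from the faster digit to the slower one.

Following the mass through these operations gives a measure on trajectories. Along each trajectory the speed drops at most $k-1$ times, and each drop comes with a jump of size $O(R)$. So each trajectory is within $O(R)$ of a path. Let $\m$ be a weak limit of the resulting measures on paths, along a sequence $R\to0$.

For $x\in R\Z$, the mass at positions $\le x$ at step $1$ is $H(w(x,R),R)$. This gives (a). At time $1$, the unstopped mass at positions $\le1$ is $H(w(1,1),1)=H(e_0,1)$. The total stopped mass is at most $\kappa(\one;0,1)$. So (b) follows from (H5).

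For almost every $(x,c)$, consider the first step after time $c$. By Lemma \ref{l:diff}, the digit of speed $j$ nearest to $x$ then has mass $R\rho_j(x,c)+o(R)$. For continuous $\zeta$, the functional $\phi\mapsto\int_{\{\phi'=j\}}\zeta(\phi(c),c)\,dc$ is continuous on paths. Dominated convergence now gives (c). The stopped mass accounts for the inequality when $j=0$.
\end{proof}

Define the non-decreasing function
\[
U(x)=\m\{\phi(1)\le x\},\qquad0\le x<1.
\]
Then $U(0)=0$ and $U\le u_1$. A path with slope $0$ stays where it is, so (c) implies
\begin{equation}\label{rho0}
\rho_0(x,c)\le U'(x)\qquad\text{for almost every }(x,c)\in(0,1)^2.
\end{equation}

We also record a crossing formula. Let $i\ne j$ be slopes. While a path has slope $i$, the quantity $\phi(c)-jc$ changes at rate $|i-j|$. By (c) and a change of variables, for almost every $y$ and all intervals $J$,
\begin{multline}\label{crossing}
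\m\{\phi:\ \phi(c)=y+jc\text{ and }\phi'(c)=i\text{ for some }c\in J\}\\
\ge|i-j|\int_J\rho_i(y+jc,c)\,dc,
\end{multline}
with equality if $i\ge1$.

\section{Regular case}\label{s:regular}

The first part of this section is also used in the general case. Fix $u\in(u_1,u_0)$, and note that $u<1$. Let $X$ be the set of $x\in(0,1)$ at which $U$ is differentiable and
\begin{equation}\label{barrier}
U(x)-U(y)\le u(x-y),\qquad0\le y\le x.
\end{equation}
The set $X$ has positive measure. Indeed, $x\mapsto\inf_{y\le x}(U(y)-uy)$ is Lipschitz and non-increasing, and it is not constant because $U\le u_1<u$. Its derivative is therefore negative on a set of positive measure, and almost every such point lies in $X$.

On $X$ we have $U'\le u<1$. By \eqref{rho0} and \eqref{constraint},
\begin{equation}\label{upper}
\rho_j(x,c)\le(u-jb(c))_+\qquad\text{for almost every }(x,c)\in X\times\{b>0\}.
\end{equation}

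Fix $x\in X$ so that \eqref{upper} holds for almost every $c$ with $b(c)>0$, and \eqref{crossing} holds for the line $c\mapsto x$. We may also require that almost no path starts or has a corner at position $x$. A path \emph{exits} at time $c$ if $\phi(c)=x$ and $\phi'(c)\ge1$. Let $\nu$ be the distribution of exit times under $\m$. Then
\begin{equation}\label{flux}
d\nu(c)=\sum_{j\ge1}j\rho_j(x,c)\,dc,
\end{equation}
and $\nu$ is supported on $[0,x]$. A path starting to the left of $x$ either exits or is counted by $U(x)$. By (H4), Proposition \ref{p:paths}(a) and \eqref{barrier},
\begin{equation}\label{balance}
tx\le ux+\nu([0,x]).
\end{equation}

\begin{proof}[Proof of Theorem \ref{t:disc} under \textup{(R2$'$)}]
Here $b=s$ almost everywhere. Recall that $\rho_j(x,c)=0$ for $c>x/j$. By \eqref{upper} and \eqref{flux},
\[
\nu([0,x])\le x\sum_{j=1}^{k-1}(u-js)_+.
\]
Together with \eqref{balance}, this contradicts \eqref{Phi}.
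\end{proof}

\begin{proof}[Proof of Theorem \ref{t:disc} under \textup{(R1$'$)}]
Let $\mu_c$ be the distribution of $\phi(c)$. As $c\to0$, it converges weakly to $t$ times Lebesgue measure on $[0,1]$. For almost every $c$, on $[0,1)$,
\[
d\mu_c\le dU+\sum_{j\ge1}\rho_j(y,c)\,dy\le dU+k\,dy.
\]
This domination by a fixed measure gives $\mu_c(X')\to t|X'|$ for every compact $X'\subset(0,1)$, as $c\to0$ through such times. Choose $X'\subset X$ compact, of positive measure, and null for the singular part of $dU$.

Since $\beta(c)\ge sc$, the set $\{b\ge s\}$ has positive measure in every neighbourhood of $0$. For almost every $c$ in this set, \eqref{upper} gives
\[
\mu_c(X')\le|X'|\sum_{j=0}^{k-1}(u-js)_+.
\]
Letting $c\to0$, we again contradict \eqref{Phi}.
\end{proof}

\section{General case}\label{s:general}

We keep $x$ and $\nu$ from Section \ref{s:regular}. Now $u<\min\{t,(s+t)/2,4s/3,1\}$. By \eqref{balance}, we will reach a contradiction once we show
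\begin{equation}\label{goal}
\nu([0,x])\le(u-s)_+x.
\end{equation}
The difficulty is that \eqref{constraint} says nothing at times when $b=0$. We must use the history of the exiting paths.

\subsection{The trail of a path}
By Proposition \ref{p:paths}(c), almost every path $\phi$ has two properties. First, its segments of positive slope lie on lines for which \eqref{crossing} holds. Second, at almost every time when its slope $j$ is positive, $\rho_j(\phi(c),c)>0$ and Proposition \ref{p:local} applies at $(\phi(c),c)$. Hence $\rho_i(\phi(c),c)\ge b(c)$ for all $i<j$. We call such paths \emph{typical}.

Let $\phi$ be typical, and let $\phi'>i$ on an interval $J$. Any other path can meet $\phi$ with slope $i$ at most once during $J$, by concavity. So \eqref{crossing} gives
\begin{equation}\label{trail}
\m\{\text{paths meeting $\phi$ with slope $i$ during $J$}\}\ge\int_J(\phi'-i)\,d\beta.
\end{equation}

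\begin{lemma}\label{l:trail}
Let $\phi$ be typical, with $\phi'\ge1$ on $(0,\tau)$ and $\phi(\tau)\le x$. Then, for $0\le c'\le\tau$,
\[
U(x)-U(\phi(\tau))+\beta(\tau)-\beta(c')\le u(x-\phi(\tau))+u(\tau-c').
\]
\end{lemma}

\begin{proof}
Let $\Lambda(c)=\int_c^\tau\phi'\cdot(u-b)$. By \eqref{trail} with $i=0$, we have $U(\phi(\tau))-U(\phi(c))\ge\int_c^\tau\phi'\,d\beta$. So \eqref{barrier} with $y=\phi(c)$ yields
\[
U(x)-U(\phi(\tau))-u(x-\phi(\tau))\le\Lambda(c),\qquad0\le c\le\tau.
\]
The function $1/\phi'$ is a non-decreasing step function with values in $(0,1]$, and $\Lambda(\tau)=0$. Hence $\int_{c'}^\tau(u-b)$ is a convex combination of values of $\Lambda$. The lemma follows.
\end{proof}

Let $A=\spt\nu$ and $B=\spt d\beta$. Note that $0\in B$. Applying Lemma \ref{l:trail} at exit times, and taking limits, we get
\begin{equation}\label{P1}
\beta(c'')-\beta(c')\le u(c''-c'),\qquad c'\le c'',\ c''\in A.
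\end{equation}

\subsection{Slow paths}
For a time $c$, let $\bar c$ be the first time at which $\beta$ takes the value $\beta(c)$. A path exiting at time $c$ is \emph{fast} if its slope is at least $2$ on $(0,\bar c)$, and \emph{slow} otherwise. Let $\nu_{\mathrm{sl}}\le\nu$ be the distribution of exit times of slow paths.

\begin{lemma}\label{l:slow}
If $c_0\in B$, $c_1\in A$ and $c_0\le c_1$, then
\[
\nu_{\mathrm{sl}}([c_0,c_1])+\beta(c_1)-\beta(c_0)\le u(c_1-c_0).
\]
\end{lemma}

\begin{proof}
For $h>0$, consider the paths which exit at some time $c$ and have slope $1$ on $(\bar c-h,c)\cap(0,1)$. Let $\nu_h$ be the distribution of their exit times. Since $\nu_h$ increases to $\nu_{\mathrm{sl}}$ as $h\to0$, it suffices to treat $\nu_h$.

Let $c'\le\tau\le c''$, where $\tau\in B$ and $\overline{c''}\le\tau+h/2$. Assume that $c''\in A$ or $c'=\tau$. We claim that
\begin{equation}\label{P2}
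\nu_h([\tau,c''])+\beta(\tau)-\beta(c')\le u(c''-c').
\end{equation}
If the first term vanishes, this is trivial or follows from \eqref{P1}. Otherwise, note that the paths counted by the first term have slope $1$ from time $(\tau-h/2)_+$ until they exit. Given $\eta>0$, choose a typical one, $\phi$, such that those to its left at time $\tau$ have mass at most $\eta$. Then $x-\phi(\tau)\le c''-\tau$.

Since $\tau\in B$, there are times $\tau'$ arbitrarily close to $\tau$ at which Proposition \ref{p:paths}(c) holds and $\rho_1(\cdot,\tau')\le\rho_0(\cdot,\tau')\le U'$ almost everywhere. Count the paths by their positions at time $\tau'$, and let $\tau'\to\tau$:
\[
\nu_h([\tau,c''])-\eta\le\int_{\phi(\tau)}^xU'\le U(x)-U(\phi(\tau)).
\]
Lemma \ref{l:trail} now gives \eqref{P2}.

Let $D(c)=\nu_h([0,c])+\beta(c)-uc$. This function is Lipschitz, and we need $D(c_1)\le D(c_0)$. Let $n$ be the density of $\nu_h$. Almost everywhere on $A\cap B$ we have $b\le u$ by \eqref{P1}, and $n\le u$ by \eqref{P2} with $c'=\tau$. Where both $n$ and $b$ are positive, $n\le\rho_1(x,\cdot)\le u-b$ by \eqref{upper}. So $D'\le0$ almost everywhere on $A\cap B$.

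It remains to show $D(q)\le D(p)$ for each component $(p,q)$ of $(c_0,c_1)\setminus(A\cap B)$. Here $p\in B$ and $q\in A$. The closed sets $A$ and $B$ are disjoint in $(p,q)$, so they alternate only finitely often on each compact subinterval. Remove each open interval which starts in $A$, ends in $B$, and meets neither set. On these intervals $D$ decreases.

What remains of $(p,q)$ is a countable union of intervals. Each has endpoints $c'\in B$ and $c''\in A$, and there is $\tau\in B\cap[c',c'']$ with
\[
\nu([c',\tau])=0\quad\text{and}\quad\beta(\tau)=\beta(c'').
\]
For such an interval, \eqref{P2} says exactly that $D(c'')\le D(c')$.
\end{proof}

\subsection{Fast paths}
This is the only place where we use $u<4s/3$.

\begin{lemma}\label{l:fast}
Fast paths have measure zero.
\end{lemma}

\begin{proof}
Suppose not. Let $c^*>0$ be the essential supremum of their exit times, and let $c_1\le1$ be the last time with $\beta(c_1)=\beta(c^*)$. Put $\sigma=\beta(c_1)-sc_1\ge0$.

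Almost all paths exiting after time $c_1$ are slow, and $c_1\in B$ unless $c_1=1$. For $c_1\le L\le1$, apply Lemma \ref{l:slow} between $c_1$ and the last point of $A\cap[c_1,L]$, if there is one. Since $\beta(c)\ge sc$, we obtain
\begin{equation}\label{later}
\nu([c_1,L])\le(u-s)_+(L-c_1)+\sigma.
\end{equation}

Let $\eta>0$, and take a typical fast path $\phi$ with exit time $\tau\in[c^*-\eta,c^*]$. Put
\[
L=x-\phi(0)=\int_0^\tau\phi'\ge\tau,\qquad\lambda=(L-c_1)_+.
\]
Since $\lambda\le L-\tau$, there is a least $\tau'\in[0,\tau]$ with $\int_0^{\tau'}(\phi'-1)=\lambda$.

Let $\mathcal M$ be the set of paths which meet $\phi$ with slope $0$ during $(0,\bar\tau)$, or with slope $1$ during $(0,\min\{\tau',\bar\tau\})$. No path does both, because $\phi'\ge2$ on $(0,\bar\tau)$. As $d\beta$ vanishes on $[\bar\tau,\tau]$, \eqref{trail} gives
\[
\m(\mathcal M)\ge2\beta(\tau)+\int_0^\tau(\phi'-2)_+\,d\beta+\int_0^{\tau'}(\phi'-1)\,d\beta.
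\]
Both integrands are non-negative and non-increasing. Because $\beta(c)\ge sc$, we may replace $d\beta$ by $s\,dc$ in a lower bound. Also $\beta(\tau)\ge sc_1+\sigma-\eta$ and $\tau\le c_1$. Thus
\begin{equation}\label{Mlower}
\m(\mathcal M)\ge s\max\{L,2c_1\}+s\lambda+2\sigma-2\eta.
\end{equation}

Each path in $\mathcal M$ either comes to rest in $(\phi(0),x]$ or exits. If it exits, then it met $\phi$ with slope $1$ at some time $c<\tau'$ and kept that slope. Its exit time is then
\[
c+x-\phi(c)=L-\int_0^c(\phi'-1)\in[c_1,L].
\]
By \eqref{barrier} and \eqref{later},
\begin{equation}\label{Mupper}
\m(\mathcal M)\le uL+\tfrac13s\lambda+\sigma.
\end{equation}

Finally, $\max\{L,2c_1\}\ge\frac23(L+c_1)$ and $\lambda\ge L-c_1$. So \eqref{Mlower} and \eqref{Mupper} give
\[
(\tfrac43s-u)L\le2\eta.
\]
Since $L\ge c^*-\eta$, this is false for small $\eta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:disc} in the general case]
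By Lemma \ref{l:fast}, $\nu=\nu_{\mathrm{sl}}$. If $\nu\ne0$, apply Lemma \ref{l:slow} with $c_0=0$ and $c_1=\max A\le x$. It gives $\nu([0,x])\le uc_1-\beta(c_1)\le(u-s)_+x$. This proves \eqref{goal}.
\end{proof}

\section{Examples}\label{s:examples}

For $p\in\R^k$, write $P_p(\theta)=\sum_{j<k}p_j\theta^j$.

\subsection{Sharpness of Theorem \ref{t:regular}}
Let $u=\Phi_k(s,t)$. If $u=1$, take $F=E\times\R$ with $\Hd E=\Pd E=s$, and any family of polynomials satisfying (R1). So assume $u<1$. Put $v_j=(u-js)_+$, so that $\sum_{j<k}v_j=t$.

Fix an integer $\ell_0>1/s$, and let $\ell_n=\ell_{n-1}^4$. Define
\begin{align*}
S&=\bigcup_{n\ge1}\{i\in\N\cap(\ell_{n-1}^3,\ell_n^3]:\ i\bmod\ell_n<s\ell_n\},\\
S_j&=\bigcup_{n\ge1}\{i\in\N\cap(\ell_n^2,\ell_{n+1}^2]:\ i\bmod\ell_n<v_j\ell_n\}.
\end{align*}
The set $S$ has lower density $s$, and $S_j$ has density $v_j$. Let $C(S)$ be the set of numbers in $[0,1]$ whose binary digits vanish outside $S$. Then $E=C(S)$ has Hausdorff dimension $s$. The set $K=\prod_jC(S_j)$ has Hausdorff and packing dimension $t$. Let $F=\{(\theta,P_p(\theta)):p\in K,\ \theta\in E\}$.

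Put $\ell=\ell_n$ and $N=\ell^3$, and truncate $\theta$ and all $p_j$ after $N$ digits. There are $2^{sN+o(N)}$ choices for $\theta$, and all its non-zero digits are at places $i$ with $i\bmod\ell<s\ell$. There are $2^{o(N)}$ choices for the first $\ell^2$ digits of the $p_j$.

The remaining digits of the $p_j$ contribute to $P_p(\theta)$ a sum $\sum_im_i2^{-i}$, with integers $0\le m_i\le kN^k$. Here $m_i=0$ unless $i\bmod\ell<u\ell$, because $v_j+js=u$ whenever $v_j>0$. Each block of $\ell$ places thus has $O(N^k2^{u\ell})$ possible sums. The places beyond $N$ contribute $O(N^k2^{-N})$ in total. Therefore $|F|_{2^{-N}}\le2^{(s+u)N+o(N)}$, and $\Hd F\le s+u$.

In the range where Theorem \ref{t:general} gives \eqref{RWbound}, that bound equals $s+\Phi_k(s,t)$. So the example also shows that Theorem \ref{t:general} is sharp there.

\subsection{Proof of Theorem \ref{t:counter}}
The set $E$ will consist of short clusters around the points of an arithmetic progression. The progression is matched to a lattice of polynomials. Inside each cluster the curves look like lines, and a small perturbation turns these lines into a second lattice. In this subsection constants may depend on $r$.

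Put $\lambda=1/(2r)$ and $g=(k-3)s\lambda/4$. For small $\delta$, let
\[
M=\delta^{-s(1-\lambda)},\qquad N=\delta^{-s\lambda},\qquad D=\delta^{-g},\qquad A=ND^2.
\]
Since $s\le1/(4r)$ and $r>k$, we have $AM^r\le\delta^{-1/3}$.

\subsubsection*{The points}
There are $\gtrsim(ND)^2=NA$ fractions in $[0,1)$ with denominator at most $ND$, and they are $(ND)^{-2}$-separated. Some interval $[q/A,(q+1)/A]$ contains $\gtrsim N$ of them. So there is a $1/N$-separated set $\Theta\subset[0,1]$, with $|\Theta|\sim N$, such that
\begin{equation}\label{farey}
\frac{q+h}A\text{ is a fraction with denominator at most }\frac AD,\qquad h\in\Theta.
\end{equation}
For $0\le i<M$, the $i$th \emph{cluster} consists of the intervals
\[
i/M+\delta^{1-\lambda}h+[0,\delta],\qquad h\in\Theta.
\]

\subsubsection*{The curves}
Consider the lattice $\Lambda=\prod_{j<k}A\delta M^j\Z$. Its spacings are $\delta^{t_j}$, where $t_j\in[2/3,1)$ and
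\[
\sum_jt_j=k-k(2g+s\lambda)-\tbinom k2s(1-\lambda)=k-\tbinom k2s=t.
\]
For $\bar p\in\Lambda$ we have $P_{\bar p}(i/M)\in A\delta\Z$.

Let $Y_i(p)=\delta^{-\lambda}P_p'(i/M)$, and let $\omega=c_0/M$ for a small constant $c_0$. Call $\bar p\in\Lambda$ \emph{good} if $Y_i(\bar p)$ is at distance at least $2\omega$ from $\Z$ for all $0\le i<M$. As $\bar p_1$ varies, $Y_i$ runs through a progression with step $AM\delta^{1-\lambda}\ll\omega$. So in any cube of side at least $\delta^{\lambda/2}$, each $i$ excludes a proportion $O(\omega)$ of the lattice points. If $c_0$ is small, at least half of them are good.

Choose a smooth $\varphi\colon\R\to[0,A]$ with $|\varphi^{(l)}|\lesssim A\omega^{-l}$ for $l\le r$, and
\[
\varphi(y)=qn\bmod A,\qquad y\in[n+\omega,n+1-\omega],\ n\in\Z.
\]
Let $\chi$ be smooth, supported in $(-\frac12,\frac12)$, and equal to $1$ on $[-\frac14,\frac14]$. Set
\[
\psi(p,\theta)=\delta\sum_{0\le i<M}\chi(M\theta-i)\,\varphi(Y_i(p)).
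\]
Then
\[
\|\psi\|_{C^r}\lesssim\delta A(M\delta^{-\lambda})^r\le\delta^{1/6}.
\]
If $\bar p$ is good, then $\psi(p,\cdot)$ is the same for all $p\in\bar p+[0,\delta]^k$, because $Y_i$ varies by only $O(\delta^{1-\lambda})\ll\omega$ on this cube.

Let $p\in[0,1]^k$ lie in such a cube, and let $\theta$ lie in the interval indexed by $(i,h)$. Put $n=\lfloor Y_i(\bar p)\rfloor$. Since $2(1-\lambda)\ge1$, Taylor's formula gives
\[
P_p(\theta)+\psi(p,\theta)\in\delta\big((q+h)n+A\Z\big)+O(\delta).
\]
By \eqref{farey}, $(q+h)\Z+A\Z$ is a progression with step at least $D$. Therefore:
\begin{itemize}
\item[($*$)] Over each of the $O(\delta^{-s})$ intervals, the values $P_p(\theta)+\psi(p,\theta)$ arising from all good cubes are covered by $O(\delta^{g-1})$ intervals of length $\delta$.
\end{itemize}

\subsubsection*{Iteration}
Take scales $\delta_n\to0$ with $\delta_1$ small and $\log\delta_{n-1}/\log\delta_n$ tending rapidly to $0$. Perform the construction at each scale, obtaining functions $\psi_n$. Start from $K_0=[0,1]^k$ and $E_0=[0,1]$. Let $K_n$ be the union of the good $\delta_n$-cubes inside $K_{n-1}$, and let $E_n$ be the union of the clusters of scale $\delta_n$ inside $E_{n-1}$. Define
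\[
K=\bigcap_nK_n,\qquad E=\bigcap_nE_n,\qquad\Pi(p,\theta)=P_p(\theta)+\sum_n\psi_n(p,\theta).
\]
The series has arbitrarily small $C^r$ norm. Since $r\ge k+1$, the family $\{\Pi(p,\cdot):p\in K\}$ is $k$-transversal and bi-Lipschitz equivalent to $K$.

We check that $\Hd E\ge s$ and $\Hd K\ge t$. Write $(d,\sigma)=(1,s)$ or $(k,t)$, and $\Delta=\delta_{n-1}$, $\delta=\delta_n$. Each cube of generation $n-1$ has $\gtrsim\Delta^d\delta^{-\sigma}$ children. A ball of radius $\rho\in[\delta,\Delta]$ meets $\lesssim(\rho/\delta)^\sigma$ children. If $\rho\ge\delta^{s/2}$, it meets $\lesssim\rho^d\delta^{-\sigma}$ children.

Let $\mu$ be the measure which splits mass equally among children. For $\rho\le\delta^{s/2}$, we get $\mu(B_\rho)\lesssim\Delta^{-d}\rho^\sigma=\rho^{\sigma-o(1)}$. For $\rho\ge\delta^{s/2}$, we get $\mu(B_\rho)\lesssim\Delta^{\sigma-o(1)}(\rho/\Delta)^d\le\rho^{\sigma-o(1)}$. The mass distribution principle gives both dimension bounds, so $F$ is an $(s,t)$-Furstenberg set of order $k$.

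Finally, on each cube of $K_{n-1}$, the sum $\sum_{m<n}\psi_m(p,\theta)$ is a fixed Lipschitz function of $\theta$ alone. Also $\sum_{m>n}|\psi_m|\le\delta_n$. By ($*$),
\[
|F|_{\delta_n}\lesssim\delta_{n-1}^{-k}\,\delta_n^{-s-1+g}.
\]
Hence $\Hd F\le s+1-g$, and $g=(k-3)s/(8r)$. \qed

\end{document}
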